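# Generalized klt threefolds without minimal models, and the limits of Batyrev's cone conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth projective threefold $X$ and a nef $\mathbb R$-divisor $H$ such that $K_X+H$ is pseudoeffective but has no minimal model. Every $(K_X+H)$-MMP contains infinitely many flips. This disproves the conjectures on existence of minimal models and termination of flips for generalized klt pairs, as stated by Hacon and Xie, in every dimension at least three. We also construct a generalized plt fourfold of general type with no birational Zariski decomposition. Finally, we show that the generalized Batyrev conjecture of Choi and Gongyo holds for klt threefolds and fails for dlt pairs in every dimension at least three.

## 1. Introduction

We work over $\mathbb C$. For a klt pair $(X,\Delta)$, the birational geometry of the classes $K_X+\Delta+H$ with $H$ ample is locally finite [BCHM]. This underlies the cone theorems for movable curves of Araujo, Lehmann and Choi–Gongyo. We study how much of this finiteness survives when $H$ reaches the boundary of the ample cone.

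### 1.1. Minimal models and termination

Classes $K_X+B+M$ with $M$ nef, possibly on a higher model, are the adjoint classes of generalized pairs [BH, BZ]. Hacon and Xie state the following conjectures for compact Kähler generalized klt pairs, which include the projective ones.

* **Existence** [HX, Conjecture 1.14]. If the adjoint class is pseudoeffective, the pair has a log terminal model.
* **Termination** [HX, Conjecture 1.15]. Every sequence of flips of the pair is finite.

Termination with scaling for these pairs is also recorded as open in [HW]. The best previous results are all positive.

* Minimal models exist if $B+M$ or $K_X+B+M$ is big [BCHM, BZ, HX]. For ordinary klt pairs with big boundary, every MMP terminates [Has].
* Minimal models exist for projective generalized lc pairs with rational data [OAI1]. For ordinary Kähler pairs, minimal models exist and the MMP with scaling terminates [HW, HuL].
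* Flips terminate for projective threefolds with NQC nef part [CT], and for Kähler fourfolds with rational data [OAI2]. Here NQC means a nonnegative combination of nef $\mathbb Q$-divisors [HL].
* For an arbitrary nef part, Hu obtains a minimal model from a birational Zariski decomposition, under an additional effectivity hypothesis [Hu].

Our main result is that both conjectures are false, even when $X$ is smooth and projective, $B=0$, and the nef part is nef on $X$ itself.

**Theorem A.** *There are a smooth projective threefold $X$ with $|K_X|\ne\emptyset$ and a nef $\mathbb R$-divisor $H$ on $X$ such that the following hold for every $t>0$.*

1. *$K_X+tH$ has no minimal model, projective or Kähler. It does not even have a weak log canonical model.*
2. *Every $(K_X+tH)$-MMP, with or without scaling, contains infinitely many flips.*
3. *Nevertheless, $K_X+tH$ has a Zariski decomposition on $X$, with positive part $tH$.*

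*For small $t$, one such MMP is eventually an infinite sequence of flops between terminal Calabi–Yau threefolds. Examples satisfying (1) and (2) exist in every dimension $n\ge3$.*

The dimension is optimal, since surfaces have no flips. The coefficients of $H$ can be taken in $\mathbb Z[\sqrt2]$. Part (3) shows that the additional hypothesis in Hu's theorem cannot be dropped.

One might try to repair the existence conjecture by asking only for a Zariski decomposition. For generalized lc pairs this also fails.

**Theorem B.** *There are a smooth projective fourfold $Y$, a smooth prime divisor $D$, and a nef and big $\mathbb R$-divisor $M$ such that $K_Y+D+M$ is big and has no Zariski decomposition on any birational model.*

### 1.2. The generalized Batyrev conjecture

Let $X$ be $\mathbb Q$-factorial and projective of dimension $d$, and let $0\le l\le d-1$. Consider curves on small $\mathbb Q$-factorial modifications of $X$ whose deformations sweep out the birational transform of a subvariety of $X$ of codimension at most $l$. Following [CG], let $\overline{\mathrm{bNM}}^l(X)\subset N_1(X)$ be the closed cone that they generate, and put
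$$\overline{\mathrm{NE}}^l(X,\Delta)=\overline{\mathrm{NE}}(X)_{K_X+\Delta\ge0}+\overline{\mathrm{bNM}}^l(X).$$
At the end of [CG], Choi and Gongyo ask whether the following holds for klt pairs.

> $(\mathrm B_l)$ For every ample $\mathbb R$-divisor $A$, the cone $\overline{\mathrm{NE}}^l(X,\Delta)$ has only finitely many $(K_X+\Delta+A)$-negative extremal rays.

For $l=d-1$ this is the cone theorem, which also holds for dlt pairs. For $l=0$ it is Batyrev's conjecture [Bat]. That case is known for klt pairs, using Birkar's boundedness theorem [Ara, Bir, Das].

For dlt pairs, Lehmann proved a cone theorem with $l=0$ [Leh]. Wu, using [Xu], proved that its negative extremal rays are spanned by free rational curves [Wu]. Neither result gives $(\mathrm B_0)$. The cases $0<l<d-1$ are left open in [CG].

**Theorem C.** *For every $d\ge3$ there are a smooth projective rational $d$-fold $X$ and a reduced simple normal crossing divisor $\Delta$ such that $(\mathrm B_l)$ fails for all $0\le l\le d-2$. For $d=3$, the divisor $\Delta$ is smooth and irreducible.*

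**Theorem D.** *The statement $(\mathrm B_l)$ holds for every projective $\mathbb Q$-factorial klt threefold pair and every $l$.*

The new case of Theorem D is $l=1$. We do not settle $(\mathrm B_l)$ for klt pairs with $d\ge4$ and $0<l<d-1$. Theorem A does not contradict the termination conjecture for ordinary or NQC pairs.

**Sources of the ideas.** Lesieutre used cyclic quotients of $E\times E\times C$ to obtain a non-uniruled threefold with infinitely many $K$-negative extremal rays [Les, Theorem 7.1]. Our threefold is of this type. The new point is that, for an irrational nef class $H$, a minimal model would have to contract a certain divisor along $H$-trivial curves, and the required curves do not exist. Theorem B uses Nakayama's projective bundle method [Nak]. Theorem D uses a count of discrepancies in the spirit of Shokurov [Sho].

## 2. Preliminaries

**Negativity lemma.** Let $q\colon W\to Y$ be a bimeromorphic morphism from a smooth projective variety onto a normal compact complex space. Suppose that an $\mathbb R$-divisor $R$ has nonpositive degree on all $q$-contracted curves and that $q_*R\ge0$. Then $R\ge0$. See [KM, Lemma 3.39], and [HX, §2] for the analytic case; note that $q$ is projective. In particular, an effective, $q$-exceptional, $q$-nef divisor is zero.

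**Asymptotic orders.** We use the following facts from [Nak, Chapter III]. Let $L$ be a pseudoeffective $\mathbb R$-divisor on a smooth projective variety, and let $\sigma_v(L)$ be its asymptotic order along a divisorial valuation $v$.

* For a big $\mathbb Q$-divisor $L$, it is the infimum of $v(s)/n$ over the nonzero sections $s$ of multiples $nL$.
* It depends only on the numerical class of $L$, and $\sigma_v(L)=\lim_{\varepsilon\downarrow0}\sigma_v(L+\varepsilon A)$ for $A$ ample.
* Adding a nef divisor does not increase it. If $L\equiv Q+(\text{nef})$ with $Q\ge0$, then $\sigma_v(L)\le v(Q)$.

Write $N_\sigma(L)=\sum_\Gamma\sigma_\Gamma(L)\Gamma$, summed over prime divisors, and $P_\sigma(L)=L-N_\sigma(L)$. We say that $L$ has a *Zariski decomposition* on a smooth birational model $p\colon W\to X$ if $P_\sigma(p^*L)$ is nef. In that case $\sigma_v(L)=v(N_\sigma(p^*L))$ for every $v$.

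A class is *movable* if it lies in the closed cone generated by linear systems without fixed divisors. The class $P_\sigma(L)$ is movable, and so is the birational pushforward of a nef class. A movable class restricts to a pseudoeffective class on every prime divisor.

**Minimal models.** We rule out a weaker notion than that of a minimal model.

**Definition 2.1.** A *weak model* of an $\mathbb R$-divisor $L$ on a smooth projective variety $X$ consists of:

* a birational morphism $p\colon W\to X$ with $W$ smooth and projective;
* a bimeromorphic morphism $q\colon W\to Y$ onto a normal compact complex space;
* a decomposition $p^*L=P+Q$, where $Q$ is effective and $q$-exceptional, and $P$ is nef and has degree zero on all $q$-contracted curves.

Any log terminal, log minimal or weak log canonical model $Y$, projective or Kähler, gives a weak model. Indeed, resolve $X\dashrightarrow Y$ by blowing up $X$. By the negativity lemma, the difference $Q$ of the pullbacks of the two adjoint classes is an effective $q$-exceptional divisor. The class of $P$ is then the pullback of the nef adjoint class of $Y$.

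**Running the MMP.** If $X$ is smooth and $H$ is nef, then $X$ with nef part $H$ is a generalized klt pair. One can run a $(K_X+H)$-MMP, with scaling of an ample divisor if desired [BZ, §4]. The reason is that, on each model $X_i$ and for each ample $A$,
$$K_{X_i}+H_i+A\sim_{\mathbb R}K_{X_i}+\Delta_i$$
for some klt boundary $\Delta_i$. Thus every negative extremal ray can be contracted, and the required flips exist by [BCHM].

## 3. The threefold

### 3.1. Construction

Let $E=\mathbb C/\mathbb Z[i]$ and $T=E\times E$, with coordinates $z_1,z_2$. Let $C$ be the smooth plane quartic with affine equation $u^4=1+y^4$. The group $\mu_4$ acts on $V=T\times C$ through
$$(z_1,z_2,y,u)\longmapsto(iz_1,iz_2,y,iu).$$

On $C$, the action fixes the four points where $u=0$ and is free elsewhere. The quotient map is $y\colon C\to\mathbb P^1$, with branch points $b_1,\dots,b_4$. On $T$, the points with nontrivial stabilizer are the sixteen $2$-torsion points. Four of them have stabilizer $\mu_4$, and twelve have stabilizer $\mu_2$.

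Let $\widetilde V$ be the blow-up of the $64$ points of $V$ with nontrivial stabilizer, and set
$$X=\widetilde V/\mu_4,\qquad f\colon X\to\mathbb P^1,\qquad g\colon X\to T/\mu_4.$$

At a point of $V$ with stabilizer $\mu_r$, where $r\in\{2,4\}$, the stabilizer acts by scalars in local coordinates $z_1,z_2,u$ centred at that point. One chart of $X$ therefore has coordinates
$$w=z_1^r,\qquad \zeta=z_2/z_1,\qquad s=u/z_1,$$
and the other charts are similar. So $X$ is smooth and projective.

The exceptional divisors of $X\to V/\mu_4$ are disjoint planes with normal bundle $\mathcal O(-r)$. Let $F$ be the sum of those with $r=4$, and $G$ the sum of those with $r=2$. Over each $b_j$ there are four components of $F$ and six components of $G$.

The remaining component $S_j$ of $f^{-1}(b_j)$ is given by $s=0$ in the chart above. It is smooth, it meets each of these ten planes transversally in a line, and $g\colon S_j\to T/\mu_4$ is birational. Put $S=\sum S_j$.

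The form $dy/u^2$ on $C$ has simple zeros at the four fixed points and no other zeros or poles. The form $dz_1\wedge dz_2\wedge dy/u^2$ is $\mu_4$-invariant. In the chart above,
$$u^4=s^4w^{4/r},\qquad u\,dz_1\wedge dz_2\wedge du=\tfrac1r\,s\,w^{4/r-1}\,dw\wedge d\zeta\wedge ds.$$
Since $u^4$ is a local coordinate at $b_j$, we obtain
$$\sum_j f^*b_j=4S+F+2G,\qquad K_X=S+G. \tag{3.1}$$
From now on $K_X$ denotes this effective divisor. If $\Phi$ is a general fibre of $f$, then
$$N:=S+\tfrac12G\equiv\Phi-\tfrac14F. \tag{3.2}$$

The generator of $\mu_4$ acts on $H^0(\Omega^1_T)$ with eigenvalues $i,i$, and on $H^0(\Omega_C^1)$ with eigenvalues $i,i,-1$. Hence $h^1(\mathcal O_X)=h^2(\mathcal O_X)=0$.

### 3.2. The nef divisor

Numerical classes on $T$ correspond to Hermitian forms on $\mathbb C^2$, and nef classes to semipositive forms. For integers $(a,c)\neq(0,0)$, the divisor $\{az_1=cz_2\}$ has class $|az_1-cz_2|^2$.

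Fix an irrational real number $\theta$, for example $\sqrt2$, and put
$$H_T=(1-\theta)\{z_1=0\}+(\theta^2-\theta)\{z_2=0\}+\theta\{z_1=z_2\}.$$
Its class is $|z_1-\theta z_2|^2$. Thus $H_T$ is nef and $H_T^2=0$.

Moreover, $H_T\cdot\Gamma>0$ for every curve $\Gamma\subset T$. Otherwise $dz_1-\theta\,dz_2$ would vanish on $\Gamma$. The subtorus generated by differences of points of $\Gamma$ would then have tangent space $\{z_1=\theta z_2\}$. But this line contains no nonzero vector of $\mathbb Z[i]^2$.

A $\mu_4$-invariant $\mathbb R$-divisor $B$ on $T$ is the pullback of an $\mathbb R$-Cartier divisor on $T/\mu_4$. Let $B_X$ be the pullback of the latter by $g$. This operation is linear and preserves effectivity and nefness. Define
$$H=(H_T)_X.$$
Then $H$ is nef, $(H|_{S_j})^2=0$, and for every irreducible curve $\Gamma\subset X$,
$$H\cdot\Gamma=0\iff g(\Gamma)\text{ is a point}. \tag{3.3}$$

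### 3.3. Two lemmas

The first lemma will force a minimal model to contract $S+G$.

**Lemma 3.1.** *Let $t\ge0$.*

*(a) If $R\ge0$ is supported on $S+G$ and $tH+R$ is movable, then $R=0$.*

*(b) Let $p\colon W\to X$ be a birational morphism from a smooth projective variety. If $0\le R\le p^*K_X$ and $tp^*H+R$ is nef, then $R=0$.*

*Proof.* (a) Fix $j$. Write the part of $R$ over $b_j$ as
$$R_j=aS_j+\sum_k c_kG_k,$$
where the $G_k$ are the components of $G$ over $b_j$. On a line in $G_k$, the divisors $H,S_j,G_k$ have degrees $0,1,-2$. Since $(tH+R)|_{G_k}$ is pseudoeffective, we get $c_k\le a/2$.

Let $F_j$ be the part of $F$ over $b_j$. By (3.1),
$$\tfrac a4f^*b_j-R_j=\tfrac a4F_j+\sum_k\left(\tfrac a2-c_k\right)G_k.$$
This divisor is effective and does not contain $S_j$. Its restriction $Z$ to $S_j$ is effective and $g$-exceptional, and $Z\neq0$ if $a>0$.

Put $h=H|_{S_j}$. The class $(tH+R)|_{S_j}\equiv th-Z$ is pseudoeffective. By Zariski decomposition on the surface $S_j$,
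$$th-Z\equiv P'+N'$$
with $P'$ nef and $N'\ge0$. Intersecting with the nef class $h$ gives $0=h\cdot P'+h\cdot N'$, so $h\cdot N'=0$. By (3.3), $N'$ is $g$-exceptional. Therefore
$$0\le P'^2=(th-Z-N')^2=(Z+N')^2.$$
The intersection form on the exceptional curves of $S_j\to T/\mu_4$ is negative definite. Hence $Z+N'=0$. It follows that $a=0$, and then all $c_k=0$.

(b) The class $tH+p_*R$ is movable, so $p_*R=0$ by (a). Thus $R$ is effective, $p$-exceptional and $p$-nef. By the negativity lemma, $R=0$. ∎

The second lemma will prevent that contraction.

**Lemma 3.2.** *If $\Gamma\subset X$ is an irreducible curve with $H\cdot\Gamma=0$, then $N\cdot\Gamma\ge0$.*

*Proof.* We may assume that $\Gamma\subset\operatorname{Supp}N$, so $f$ contracts $\Gamma$. By (3.3), $g$ also contracts $\Gamma$. Since $V/\mu_4\to(T/\mu_4)\times\mathbb P^1$ is finite, $\Gamma$ lies in an exceptional plane of $X\to V/\mu_4$. On each such plane, $\Phi$ is trivial and $-F$ is nef. Now apply (3.2). ∎

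## 4. Proof of Theorem A

**Part (1).** Suppose that $K_X+tH$ has a weak model, with the notation of Definition 2.1. Put $R=p^*K_X-Q$. Then
$$P=tp^*H+R.$$
For every $q$-contracted curve $\Gamma$, we have $R\cdot\Gamma=-tp^*H\cdot\Gamma\le0$. Also $q_*R=q_*p^*K_X\ge0$. The negativity lemma gives $R\ge0$. Since $Q\ge0$, we also have $R\le p^*K_X$. Lemma 3.1(b) now gives $R=0$, that is,
$$P=tp^*H,\qquad Q=p^*K_X. \tag{4.1}$$
So far we have used only $t\ge0$.

Now use $t>0$. By (4.1), every $q$-contracted curve has $p^*H$-degree zero. By Lemma 3.2, $p^*N$ is therefore $q$-nef. On the other hand,
$$0\le p^*N\le p^*K_X=Q,$$
so $p^*N$ is effective and $q$-exceptional. The negativity lemma gives $p^*N=0$, which is false.

**Part (2).** By §2, the MMP can be continued until it reaches a minimal model or a Mori fibre space. The first is excluded by (1). The second is excluded because $K_X+tH$ is pseudoeffective. Each divisorial contraction lowers the Picard number, so all but finitely many steps are flips. The same argument applies to the Kähler MMP of [HX].

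**Part (3).** Since $H$ is nef, $N_\sigma(K_X+tH)\le K_X$. Thus the movable class $P_\sigma(K_X+tH)$ equals $tH+R$ with $0\le R\le K_X$. Lemma 3.1(a) gives
$$P_\sigma(K_X+tH)=tH,\qquad N_\sigma(K_X+tH)=S+G. \tag{4.2}$$

**The sequence of flops.** Run the ordinary $K_X$-MMP to a terminal minimal model $Y_0$. By (4.1) with $t=0$, it contracts $S+G$. Hence $K_{Y_0}\sim0$. Also $h^1(\mathcal O_{Y_0})=h^2(\mathcal O_{Y_0})=0$, since terminal singularities are rational.

For small $t>0$, the finitely many steps of this MMP are also $(K_X+tH)$-negative. Continue the $(K_X+tH)$-MMP from $Y_0$. On every later model $Y_i$, the class $K_{Y_i}+tH_i\equiv tH_i$ is movable, so no divisor is contracted. Every later step is therefore a flop. By (2), there are infinitely many.

**Higher dimensions.** Let $J$ be an abelian variety of dimension $n-3$, and pull back $K_X$, $H$ and $N$ to $X\times J$. Given a weak model of $K_{X\times J}+tH$, we obtain as before
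$$P=tp^*H+R,\qquad 0\le R\le p^*K_{X\times J}.$$
Apply Lemma 3.1(b) on a general fibre of $W\to J$. It shows that no component of $R$ dominates $J$. Every component of $K_{X\times J}$ does dominate $J$, so $R$ is $p$-exceptional. It is also $p$-nef, hence zero. The rest of the proofs of (1) and (2) is unchanged. ∎

**Remark.** If $\theta$ is rational, the same formula gives a divisor $H$ numerically equivalent to a semiample one, and the ordinary threefold MMP applies. So in this one-parameter family, $K_X+H$ has a minimal model if and only if $\theta\in\mathbb Q$.

## 5. Proof of Theorem B

Keep the notation of §3. Choose a very ample divisor $A$ on $X$ such that $A-\{z_2=0\}_X$ is nef, and put
$$\phi(b)=\sigma_{S_1}(K_X+H+bA).$$
By (4.2), $\phi(b)\to1$ as $b\downarrow0$. The next lemma shows that $\phi$ has infinite slope at $0$.

**Lemma 5.1.** *There are arbitrarily large integers $a$ such that*
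$$K_X+H+a^{-4}A\equiv Q_a+(\text{nef}),$$
*where $Q_a\ge0$ has coefficient $1-\frac1{8a^2}$ along $S_1$.*

*Proof.* By Dirichlet's theorem, there are integers $c$ and arbitrarily large $a$ with $|\theta-c/a|\le a^{-2}$. Put $B=\{2az_1=2cz_2\}\subset T$ and $m=1/(8a^2)$. The class of $mB$ is
$$\tfrac12\left|z_1-\tfrac caz_2\right|^2\le|z_1-\theta z_2|^2+a^{-4}|z_2|^2.$$
Hence $H+a^{-4}A-mB_X$ is nef.

The divisor $B$ contains all $2$-torsion points, and $\widetilde V\to X$ has ramification index $4$ over $F$. So $B_X\ge\frac14F$. Also $B_X$ does not contain $S_1$, because $S_1$ dominates $T/\mu_4$.

By (3.1) and (3.2), $K_X\equiv\Phi-\frac14F+\frac12G$. We can therefore take
$$Q_a=(1-m)(S+G)+m\left(\Phi+\tfrac12G+B_X-\tfrac14F\right)\equiv K_X+mB_X.\qquad∎$$

Let $\pi\colon Y=\mathbb P(\mathcal O_X\oplus\mathcal O_X(A))\to X$ be the bundle of rank one quotients. Its tautological class $\xi$ is nef and big. Let $D\sim\xi-\pi^*A$ be the negative section, so that $K_Y+D\sim\pi^*K_X-\xi$. Put $M=\pi^*H+2\xi$, which is nef and big. Then
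$$L:=K_Y+D+M\equiv\pi^*(K_X+H)+\xi$$
is big.

Trivialize $A$ near the generic point of $S_1$, and let $x$ be the resulting fibre coordinate vanishing on $D$. For each integer $k\ge1$, define a divisorial valuation of $\mathbb C(Y)=\mathbb C(X)(x)$ by
$$v_k\Big(\sum_jh_jx^j\Big)=\min_j\big(\operatorname{ord}_{S_1}h_j+kj\big).$$

**Step 1: $\sigma_{v_k}(L)<1$ for every $k$.** For $0\le b\le1$,
$$L\equiv\pi^*(K_X+H+bA)+bD+(1-b)\xi.$$
Take $b=a^{-4}$ as in Lemma 5.1. Then
$$\sigma_{v_k}(L)\le1-\frac1{8a^2}+\frac k{a^4},$$
which is less than $1$ when $a^2>8k$.

**Step 2: $\sigma_{v_k}(L)\to1$ as $k\to\infty$.** Given $\varepsilon>0$, choose a $\mathbb Q$-divisor $L'$ on $X$ such that both $L'-(K_X+H)$ and $K_X+H+\varepsilon A-L'$ are ample. For sufficiently divisible $n$, every section of $n(\pi^*L'+\xi)$ has the form $\sum_{j=0}^nh_jx^j$ with $h_j\in H^0(X,nL'+jA)$. Each nonzero $h_j$ satisfies
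$$\operatorname{ord}_{S_1}h_j\ge n\,\phi(j/n+\varepsilon).$$
Consequently,
$$\sigma_{v_k}(L)\ge\sigma_{v_k}(\pi^*L'+\xi)\ge\inf_{b>0}\big(\phi(b)+kb\big)-k\varepsilon.$$
Let $\varepsilon\to0$. The remaining infimum tends to $1$ as $k\to\infty$, because $\phi\ge0$ and $\phi(b)\to1$ as $b\downarrow0$.

**Step 3.** Suppose that $L$ has a Zariski decomposition on a model $W$, with negative part $N_W$. Then $\sigma_{v_k}(L)=v_k(N_W)$ for all $k$.

For each nonzero rational function $h$, the number $v_k(h)$ is an affine function of $k$ for $k\gg0$. If $B$ is a very ample divisor on $W$ and $h_1,\dots,h_e\in\mathbb C(Y)$ form a basis of $H^0(W,B)$, then $v_k(B)=-\min_iv_k(h_i)$. This too is affine for $k\gg0$.

Since $N_W$ is a real linear combination of very ample divisors, $\sigma_{v_k}(L)$ is affine in $k$ for $k\gg0$. It is bounded, so it is eventually constant. This contradicts Steps 1 and 2. ∎

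## 6. Proof of Theorem C

From now on, $X$ no longer denotes the threefold of §3.

Let $\mathrm{Amp}_k(X)$ be the cone of classes whose augmented base locus has dimension less than $k$. We use the inclusion
$$\overline{\mathrm{bNM}}^l(X)\subset\overline{\mathrm{Amp}}_{d-l}(X)^\vee \tag{6.1}$$
from [CG, §1]; see also [Pay].

### 6.1. The pair

Let $Z$ be the blow-up of $\mathbb P^2$ at the nine base points of a general pencil of cubics. Then $-K_Z$ is nef. The infinite Mordell–Weil group acts on $Z$ by automorphisms. Hence $Z$ has infinitely many $(-1)$-curves, and there are infinitely many classes of pullbacks of lines under birational morphisms $Z\to\mathbb P^2$ contracting nine disjoint $(-1)$-curves.

Let $m=d-2$, let $B$ be very ample on $Z$, and set
$$\pi\colon X=\mathbb P\Big(\bigoplus_{i=0}^m\mathcal O_Z(iB)\Big)\to Z.$$
The tautological class $\xi$ is nef and $\pi$-ample. So $a\xi+\pi^*A'$ is ample whenever $a>0$ and $A'$ is ample.

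The summands define divisors $D_i\sim\xi-i\pi^*B$ with simple normal crossings and $\bigcap_{i=0}^mD_i=\emptyset$. Put
$$\Delta=D_1+\dots+D_m,\qquad A=\tfrac12(\xi+\pi^*B).$$
Then $A$ is ample and $K_X+\Delta\sim\pi^*K_Z-\xi$.

### 6.2. The rays

Fix $l$, and choose an integer $p$ and a curve $c\subset Z$ as follows.

* If $1\le l\le d-2$, put $p=d-1-l$ and let $c$ be any $(-1)$-curve.
* If $l=0$, put $p=m$ and let $c$ be the pullback of a general line under any of the morphisms above.

In both cases $1\le p\le m$. Let $\gamma$ be the class of the lift of $c$ to the section $\bigcap_{i\ne p}D_i$. Then $D_p\cdot\gamma=0$ and $\xi\cdot\gamma=pB\cdot c$. Hence
$$(K_X+\Delta+A)\cdot\gamma=K_Z\cdot c-\tfrac{p-1}2B\cdot c<0.$$
As $c$ varies, the classes $\gamma$ span infinitely many rays. It remains to show that each is an extremal ray of $\overline{\mathrm{NE}}^l(X,\Delta)$.

**Membership.** For $h_i\in H^0(c,(p-i)B|_c)$, consider the quotient
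$$(h_0,\dots,h_{p-1},1,0,\dots,0)\colon\bigoplus_{i=0}^m\mathcal O_c(iB)\to\mathcal O_c(pB).$$
These quotients define curves of class $\gamma$. They cover a dense subset of $\pi^{-1}(c)\cap\bigcap_{i>p}D_i$, which has dimension $p+1$. For $l\ge1$, this subvariety has codimension $l$. For $l=0$, letting the line move gives a family covering $X$. Thus $\gamma\in\overline{\mathrm{bNM}}^l(X)$.

**Extremality.** Choose $M\in c^\perp\subset N^1(Z)$ as follows.

* If $l\ge1$, let $\beta$ be the contraction of $c$, and let $M$ be the pullback by $\beta$ of an ample class.
* If $l=0$, let $M=\sum a_ie_i$, where the $e_i$ are the nine exceptional curves disjoint from $c$ and $0<1-a_i\ll1$.

In both cases $M$ ranges over a nonempty open subset of $c^\perp$, and $M-K_Z$ is ample. In the first case this follows from Nakai's criterion. In the second, $M-K_Z\equiv3c-\sum(1-a_i)e_i$.

For small $s>0$, put $L=\pi^*M+sD_p$. These classes fill a nonempty open subset of the hyperplane $\gamma^\perp\subset N^1(X)$. The class
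$$L-(K_X+\Delta)\equiv\pi^*(M-K_Z-spB)+(1+s)\xi$$
is ample, so $L$ is nonnegative on $\overline{\mathrm{NE}}(X)_{K_X+\Delta\ge0}$.

We claim that $L\in\overline{\mathrm{Amp}}_{d-l}(X)$. For $l=0$, this holds because $L$ is effective. For $l\ge1$ and each $i$, write
$$L\equiv\pi^*M_i+sD_i,\qquad M_i=M+s(i-p)B.$$
If $i\ge p$, then $M_i$ is nef. If $i<p$, then
$$M_i=\beta^*\beta_*M_i+s(p-i)(B\cdot c)\,c,$$
and $\beta_*M_i$ is ample for small $s$. So for every ample $A'$, the augmented base locus of $L+A'$ lies in
$$\bigcap_{i\ge p}D_i\ \cap\ \bigcap_{i<p}\big(D_i\cup\pi^{-1}(c)\big)\ =\ \pi^{-1}(c)\cap\bigcap_{i\ge p}D_i.$$
This set has dimension $p=d-l-1$, which proves the claim.

By (6.1), all these classes $L$ are nonnegative on $\overline{\mathrm{NE}}^l(X,\Delta)$. Their common kernel is $\mathbb R\gamma$. Hence $\gamma$ spans an extremal ray. ∎

## 7. Proof of Theorem D

We first bound Cartier indices uniformly over all MMPs of a fixed klt threefold pair. When $\Delta$ or $K_X+\Delta$ is big, such a bound is known in every dimension [HQZ]. Here we need it without bigness.

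**Lemma 7.1.** *Fix $0<\delta\le1$ and an integer $n\ge0$. There is a positive integer $r=r(\delta,n)$ with the following property. Let $(Y,B)$ be a projective $\mathbb Q$-factorial threefold pair with $B\ge0$. Suppose that all its log discrepancies are at least $\delta$, and that at most $n$ exceptional divisors over $Y$ have log discrepancy less than $1+\delta$. Then $rG$ is Cartier for every integral Weil divisor $G$ on $Y$.*

*Proof.* We use induction on $n$.

*Case 1: every exceptional divisor has log discrepancy greater than $1$.* This includes the case $n=0$. The variety $Y$ is terminal. By Mori's classification [Mor, Rei], a point of index $m\ge5$ is analytically of the form
$$\{xy=\psi(z^m,u)\}\subset\mathbb C^4/\tfrac1m(a,-a,1,0),\qquad\gcd(a,m)=1.$$

Over such a point there is an exceptional divisor of discrepancy $j/m$ for each $1\le j<m$ (cf. [Sho]). Indeed, give $z,u$ the weights $j/m,1$, and let $k\in\mathbb Z_{>0}$ be the weighted order of $\psi$. Give $x,y$ the weights $\{ja/m\}$ and $k-\{ja/m\}$, where the braces denote the fractional part. This weight vector is primitive because $u$ has weight $1$. The weighted blow-up has a reduced irreducible exceptional divisor, of discrepancy
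$$(k+j/m+1)-k-1=j/m.$$

Adding the boundary $B$ does not increase discrepancies. Hence every point of $Y$ has index $m\le\max\{4,(n+1)/\delta\}$. At a terminal threefold point of index $m$, the divisor $mG$ is Cartier for every $\mathbb Q$-Cartier Weil divisor $G$ [Kaw, Corollary 5.2]. This settles Case 1.

*Case 2: some exceptional divisor $F$ has log discrepancy $\alpha\le1$.* By [BCHM, Corollary 1.4.3], there is a projective birational morphism $h\colon Y'\to Y$ with $Y'$ $\mathbb Q$-factorial and with $F$ as its only exceptional divisor. Then $\rho(Y'/Y)=1$ and $-F$ is $h$-ample. The crepant pullback $(Y',B')$ satisfies the hypotheses with $n-1$ in place of $n$. Put $r'=r(\delta,n-1)$.

The coefficient of $F$ in $B'+\alpha F$ is $1$. Let $\widetilde F$ be the minimal resolution of the normalization of $F$. Adjunction gives
$$(K_{Y'}+B'+\alpha F)|_{\widetilde F}=K_{\widetilde F}+\Theta,\qquad\Theta\ge0.$$

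The surface $\widetilde F$ is covered by $h$-contracted curves $\Gamma$ with $-K_{\widetilde F}\cdot\Gamma\le3$. If $h(F)$ is a curve, take the components of general fibres. If $h(F)$ is a point, then $-(K_{\widetilde F}+\Theta)$ is big. So $\widetilde F$ is $\mathbb P^2$ or has a ruling, and we take lines or fibres of the ruling.

A general such curve has $\Theta\cdot\Gamma\ge0$, and therefore $0<-\alpha F\cdot\Gamma\le3$. Thus
$$e:=-r'F\cdot\Gamma$$
is a positive integer with $e\le3r'/\delta$.

Write $h^*G=G'+cF$, where $G'$ is the strict transform. Intersecting with $\Gamma$ gives $ec=r'G'\cdot\Gamma\in\mathbb Z$. So $r'e\,h^*G$ is Cartier. The morphism $h$ is the contraction of a negative extremal ray of the klt pair $(Y',B'+\varepsilon F)$ for small $\varepsilon>0$. By the contraction theorem [KM, Theorem 3.7(4)], $r'eG$ is Cartier. There are only finitely many possible values of $e$, which completes the induction. ∎

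*Proof of Theorem D.* The case $l=2$ is the cone theorem, so let $l\in\{0,1\}$. Put $D=K_X+\Delta$ and $\mathcal C=\overline{\mathrm{NE}}^l(X,\Delta)\subset\overline{\mathrm{NE}}(X)$.

By [KM, Proposition 2.36], $(X,\Delta)$ satisfies the hypotheses of Lemma 7.1 for some $\delta$ and $n$. Log discrepancies do not decrease in a $D$-MMP, and fewer than $\rho(X)$ divisors are contracted. So the single integer $r=r(\delta,n+\rho(X))$ works on every model in every $D$-MMP.

Let $\varphi\colon X\dashrightarrow X'$ be a finite sequence of steps of a $D$-MMP, and let $\Gamma\subset X'$ be a curve with $0<-\varphi_*D\cdot\Gamma\le6$. Its numerical pullback $\gamma\in N_1(X)$ is defined by $G\cdot\gamma=\varphi_*G\cdot\Gamma$. Let $\mathcal G$ be the set of all such classes that lie in $\mathcal C$.

Every $\gamma\in\mathcal G$ takes values in $\frac1r\mathbb Z$ on Cartier divisors, so $\mathcal G$ lies in a lattice. If $A$ is ample and $(D+A)\cdot\gamma<0$, then $A\cdot\gamma<6$, so $\gamma$ lies in a bounded part of $\overline{\mathrm{NE}}(X)$. Therefore
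$$\{\gamma\in\mathcal G:(D+A)\cdot\gamma<0\}\ \text{ is finite for every ample }A. \tag{7.1}$$
The rays spanned by $\mathcal G$ can thus accumulate only on $D^\perp$. It follows that the cone
$$\mathcal C'=\overline{\mathrm{NE}}(X)_{D\ge0}+\sum_{\gamma\in\mathcal G}\mathbb R_{\ge0}\gamma\ \subset\ \mathcal C$$
is closed. By (7.1), it suffices to prove $\mathcal C'=\mathcal C$.

Suppose not. Choose a class $L$ that is positive on $\mathcal C'\setminus\{0\}$ and negative somewhere on $\mathcal C$. Positivity on $\overline{\mathrm{NE}}(X)_{D\ge0}\setminus\{0\}$ means, by duality, that $L=aD+H$ with $a\ge0$ and $H$ ample. Since $L$ is not nef, $a>0$, and we rescale so that $a=1$. The class $L$ is negative somewhere on $\overline{\mathrm{bNM}}^l(X)$, so (6.1) gives $L\notin\overline{\mathrm{Amp}}_{3-l}(X)$.

Run the $D$-MMP with scaling of $H$ for as long as the scaling number exceeds $1$. Each step is both $D$-negative and $L$-negative. By [BCHM], the process ends with $L$ nef or with a Mori fibre space.

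* If $l=1$, then $L$ is not movable, so it cannot become nef after flips alone. Thus, after finitely many flips, we meet a ray of divisorial or fibre type. Curves in this ray sweep out a divisor or the whole model. Its numerical pullback therefore lies in $\overline{\mathrm{bNM}}^1(X)$.
* If $l=0$, then $L$ is not pseudoeffective, so we meet a ray of fibre type. Its numerical pullback is nonnegative on effective divisors, and so lies in $\overline{\mathrm{bNM}}^0(X)$ by [BDPP].

In either case, the cone theorem provides a curve $\Gamma$ in this ray with $0<-\varphi_*D\cdot\Gamma\le6$. Its numerical pullback belongs to $\mathcal G$ and has negative $L$-degree. This contradicts the choice of $L$. ∎

## References

* [Ara] C. Araujo, *The cone of pseudo-effective divisors of log varieties after Batyrev*, Math. Z. 264 (2010).
* [Bat] V. Batyrev, *The cone of effective divisors of threefolds*, Contemp. Math. 131 (1992).
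* [Bir] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).
* [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
* [BH] C. Birkar, Z. Hu, *Polarized pairs, log minimal models, and Zariski decompositions*, Nagoya Math. J. 215 (2014).
* [BZ] C. Birkar, D.-Q. Zhang, *Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs*, Publ. Math. IHÉS 123 (2016).
* [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
* [CT] G. Chen, N. Tsakanikas, *On the termination of flips for log canonical generalized pairs*, Acta Math. Sin. (Engl. Ser.) 39 (2023).
* [CG] S. R. Choi, Y. Gongyo, *On a generalized Batyrev's cone conjecture*, arXiv:2002.11071.
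* [Das] O. Das, *Finiteness of log minimal models and nef curves on 3-folds in characteristic $p>5$*, arXiv:1711.10901.
* [HW] C. Hacon, P. Wang, *Termination of the Kähler MMP with scaling*, arXiv:2611.29683.
* [HX] C. Hacon, L. Xie, *On the Kähler MMP and the transcendental base-point-free theorem*, arXiv:2607.24986.
* [HL] J. Han, Z. Li, *Weak Zariski decompositions and log terminal models for generalized polarized pairs*, arXiv:1806.01234.
* [HQZ] J. Han, L. Qi, Z. Zhuang, *Boundedness in general type MMP*, arXiv:2506.20183.
* [Has] K. Hashizume, *Full termination of MMP for klt pairs with big boundaries*, arXiv:2609.33679.
* [Hu] Z. Hu, *$P$-trivial MMP, Zariski decompositions and minimal models for generalised pairs*, arXiv:2501.07551.
* [HuL] Z. Hu, K. Liu, *Good minimal models and termination with scaling for compact Kähler pairs*, arXiv:2611.41013.
* [Kaw] Y. Kawamata, *Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces*, Ann. of Math. 127 (1988).
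* [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.
* [Leh] B. Lehmann, *A cone theorem for nef curves*, arXiv:0807.2294.
* [Les] J. Lesieutre, *Some constraints on positive entropy automorphisms of smooth threefolds*, arXiv:1503.07834.
* [Mor] S. Mori, *On 3-dimensional terminal singularities*, Nagoya Math. J. 98 (1985).
* [Nak] N. Nakayama, *Zariski-decomposition and abundance*, MSJ Memoirs 14, 2004.
* [OAI1] OpenAI, *Minimal models and Mori fibre spaces for generalized log canonical $\mathbb Q$-pairs*, preprint, September 2026, github.com/openai/math.
* [OAI2] OpenAI, *Termination of generalized log canonical flips on compact Kähler fourfolds*, preprint, October 2026, github.com/openai/math.
* [Pay] S. Payne, *Stable base loci, movable curves, and small modifications, for toric varieties*, Math. Z. 253 (2006).
* [Rei] M. Reid, *Young person's guide to canonical singularities*, Proc. Sympos. Pure Math. 46 (1987).
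* [Sho] V. V. Shokurov, *3-fold log models*, J. Math. Sci. 81 (1996).
* [Wu] J. Wu, *The exact nef-curve cone formula for dlt pairs*, arXiv:2611.34041.
* [Xu] Z. Xu, *Free rational curves on singular Fano varieties*, arXiv:2611.30137.
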